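\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ms}{\overline{\mathcal M}}
\newcommand{\Mb}{\overline M}
\newcommand{\Mt}{\widetilde M}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PMod}{\operatorname{PMod}}

\title[Orbifold compactifications of moduli of curves]{Hyperbolicity and uniformization of orbifold compactifications of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

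\begin{document}

\begin{abstract}
Giving the boundary of the Deligne--Mumford compactification an orbifold structure of order $r$ produces a stack whose fundamental group is the mapping class group modulo $r$-th powers of Dehn twists. We prove that, in every positive genus and for any number of marked points, its universal cover is Kobayashi hyperbolic if and only if $r\geq 7$. We also prove that this cover is Stein for every $r\geq 7$. As a consequence, the Bogomolov--Katzarkov surfaces of exponents $8$, $12$, $16$, $20$ and $24$, which were left open by Eyssidieux and Funar, have holomorphically convex universal covers. The main step is to show that the Hodge structures on $SU(2)$ conformal blocks have an ample total Griffiths class.
\end{abstract}

\maketitle

\section{Introduction}

The moduli stack of smooth $n$-pointed curves of genus $g$ is a quotient
\[
\mathcal M_{g,n}=[\mathcal T_{g,n}/\PMod_{g,n}]
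\]
of Teichm\"uller space, which is Stein and Kobayashi hyperbolic. Its Deligne--Mumford compactification has no such uniformization, since it is simply connected and its coarse space contains rational curves.

One may try to recover a uniformization by giving the boundary an orbifold structure of order $r$. The resulting smooth proper stack $\Ms_{g,n}[r]$ has fundamental group
\[
\Gamma_{g,n}[r]=\PMod_{g,n}/\langle\, r\text{-th powers of all Dehn twists}\,\rangle .
\]
We write $\Mt_{g,n}[r]$ for the normal complex space underlying its universal cover.

Eyssidieux and Funar \cite{EF1} studied these stacks in connection with the Shafarevich problem, which asks whether the universal cover of a given projective variety is holomorphically convex. Bogomolov and Katzarkov \cite{BK} had proposed a series of surfaces $S(r)$ as possible counterexamples, and these surfaces map to $\Ms_{g,1}[r]$. Using quantum representations, Eyssidieux and Funar proved that the universal cover of $S(r)$ is holomorphically convex when
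\[
r\notin\{1,2,3,4,6,8,12,16,20,24\}.
\]
They also raised the Shafarevich problem for the stacks themselves. In \cite{EF2}, they combined quantum representations with the work of Gibney, Keel and Morrison \cite{GKM} to show that the universal cover is Stein for most of their compactifications. At order five, Deroin and March\'e \cite{DM} found complex hyperbolic structures for five values of $(g,n)$, after contracting elliptic tails.

Two difficulties remain. First, a Stein universal cover does not exclude entire curves, as abelian varieties show. Second, the representations of \cite{EF1} descend to order $r$ when their level, in the normalization of Section~\ref{sec:quantum}, is an odd divisor of $r$ or a divisor of $r/4$. For $r=8,10,12,16,20,24$, this supplies only levels at most six.

Our aim is to overcome both difficulties with one argument that works for all $r\geq7$. We use the variations of Hodge structure on conformal blocks constructed by Godfard \cite{God1}, who asked for a further study of their period maps. Each block has a nef Griffiths class. We do not compute these classes individually. Instead, we average them in genus zero with Frobenius--Perron weights, and find that the average is a positive multiple of the ample class $\kappa_1$. A theorem of \cite{GKM} then carries the positivity to higher genus:
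\begin{itemize}
\item At every level $r\geq7$, the sum of the Griffiths classes of the $SU(2)$ conformal blocks, over even colours and Galois conjugates, is ample on $\Mb_{g,n}$ (Theorem~\ref{thm:ample}).
\end{itemize}

Dehn twists can have order $4r$ on these blocks. We remove the factor four by replacing each block with a subalgebra of its endomorphism bundle, without changing the kernel of the differential of the period map. This gives the following results for $g\geq1$.
\begin{itemize}
\item The space $\Mt_{g,n}[r]$ is Kobayashi hyperbolic if and only if $r\geq7$. In this range, the coarse space of a suitable finite \'etale cover of $\Ms_{g,n}[r]$ is hyperbolic, and all its subvarieties are of general type (Theorem~\ref{thm:main}).
\item The space $\Mt_{g,n}[r]$ is Stein for every $r\geq7$. For $r=5$, it is holomorphically convex but not Stein (Theorems~\ref{thm:main} and~\ref{thm:five}).
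\item The universal cover of $S(r)$ is holomorphically convex for every $r\geq7$ (Theorem~\ref{thm:BK}).
\end{itemize}
For most orders, the last two statements overlap with \cite{EF1,EF2}, and the idea of applying \cite{GKM} to these stacks comes from \cite{EF2}. To our knowledge, the ampleness theorem, the hyperbolicity theorem, and the Stein property at the six orders listed above are new. Together with \cite{EF1}, the last statement reduces the exceptional exponents to $1,2,3,4,6$.

Sections~\ref{sec:VHS} and~\ref{sec:moduli} contain what we need about Hodge theory and moduli spaces. In Section~\ref{sec:quantum}, we recall the quantum representations and show that two small blocks are not unitary. Section~\ref{sec:main} proves ampleness and constructs a variation on $\Ms_{g,n}[r]$. Sections~\ref{sec:unif} and~\ref{sec:BK} apply it to the stacks and to the surfaces.

Holomorphic convexity at the orders $2,3,4,6$ is not addressed here. For even $r$, we also do not decide whether $\Mt_{g,n}[r]$ is smooth.

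All stacks are over $\C$ and are treated analytically. Divisor classes have rational coefficients, and we identify such classes on a Deligne--Mumford stack with classes on its coarse space. We always assume $2g-2+n>0$ and $r\geq2$. The letter $g$ denotes a positive integer, except in Section~\ref{sec:quantum}, where genus zero is allowed.

\section{Variations of Hodge structure (VHS)}\label{sec:VHS}

In this section, $\mathcal X$ is a connected smooth proper Deligne--Mumford stack with projective coarse space. We refer to \cite{CMP,Del} for the standard theory.

\subsection{The Griffiths class}

By a VHS we mean a polarized complex variation of Hodge structure. It is a flat bundle $(V,\nabla)$ with a Hermitian metric and a smooth orthogonal decomposition $V=\bigoplus_pV^p$ such that
\[
\nabla=\nabla^h+\theta+\theta^*.
\]
Here $\nabla^h$ is a unitary connection preserving each $V^p$, and the Higgs field $\theta$ is a $(1,0)$-form mapping $V^p$ to $V^{p-1}$. Each $V^p$ is a holomorphic bundle, and $\theta$ is the differential of the local period maps. We allow rational indices $p$. Splitting $V$ according to $p$ modulo $\Z$ reduces this to the usual definition.

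We use three classical facts.
\begin{enumerate}[label=H\arabic*.]
\item The Hodge components of a global flat section are flat. In particular, $\theta=0$ if the monodromy is trivial.
\item The monodromy representation is semisimple.
\item A horizontal holomorphic map from $\C$ to a period domain is constant.
\end{enumerate}

\begin{defn}
The \textbf{Griffiths class} of $V$ is $\tau(V)=\sum_p p\,c_1(V^p)$. A holomorphic disc in a chart of $\mathcal X$ is \textbf{null for $V$} if the pullback of $\theta$ to it vanishes.
\end{defn}

The Griffiths class is additive under direct sums. Since $c_1(V)=0$, it is unchanged by shifting the indices, and
\begin{equation}\label{eq:tensor}
\tau(V\otimes V')=(\rk V')\,\tau(V)+(\rk V)\,\tau(V').
\end{equation}
The curvature of $\nabla^h$ is $-[\theta,\theta^*]$. Hence $\tau(V)$ is represented by
\[
\omega_V=\frac{i}{2\pi}\Tr(\theta\wedge\theta^*),
\]
a semipositive form with the same kernel as $\theta$.

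\begin{lem}\label{lem:griffiths}
The class $\tau(V)$ is nef. Moreover:
\begin{enumerate}
\item If $\dim\mathcal X=1$ and $\deg\tau(V)=0$, then the monodromy preserves a positive definite Hermitian form.
\item If $\tau(V)$ is ample, then every null disc is constant.
\end{enumerate}
\end{lem}

\begin{proof}
Nefness follows from $\omega_V\geq0$. In (1), we have $\theta=0$, so the metric is flat.

For (2), consider in each chart the points that are not isolated in their fibre of the period map. By Remmert's theorem on fibre dimension, they form a closed analytic subset. These subsets define a closed substack $\mathcal P\subseteq\mathcal X$, which contains every irreducible positive-dimensional germ of a fibre.

Suppose that $\mathcal P$ is nonempty, and let $\mathcal P'$ be an irreducible component, of dimension $e\geq1$. At a general point of $\mathcal P'$, the restriction of the period map to $\mathcal P'$ is not locally injective, so it is not an immersion. Thus $\omega_V^e$ vanishes on $\mathcal P'$. This gives $\tau(V)^e\cdot\mathcal P'=0$, contradicting ampleness.
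\end{proof}

\subsection{Passing to a commutant}

\begin{lem}\label{lem:commutant}
Let $B\subseteq\End V$ be the local system of elements with finite monodromy orbit, and let $W\subseteq\End V$ be its commutant. Then $W$ is a sub-VHS, and $V$ and $W$ have the same null discs.
\end{lem}

\begin{proof}
On a suitable finite \'etale cover, $B$ is the space of global flat sections of $\End V$. By H1, it is spanned by flat sections $b$ of pure Hodge degree. The operators $[b,\cdot\,]$ are flat and homogeneous. Their common kernel $W$ is therefore a flat graded subbundle, and hence a sub-VHS.

For such a section $b$, the three terms of
\[
0=\nabla b=\nabla^hb+[\theta,b]+[\theta^*,b]
\]
have different Hodge degrees, so each vanishes. Consequently, $\theta(v)$ and $\theta(v)^*$ belong to $W$ for every tangent vector $v$.

The Higgs field of $W$ in the direction $v$ is $[\theta(v),\cdot\,]$. If it vanishes, then $\theta(v)$ commutes with $\theta(v)^*$. A normal nilpotent operator is zero, so $\theta(v)=0$. The converse is immediate.
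\end{proof}

\section{Moduli spaces of curves}\label{sec:moduli}

This section recalls two facts about divisors and examines the loci responsible for the bound $r\geq7$.

\subsection{Divisors}

A one-dimensional stratum of a moduli space of stable curves is the image of a gluing map with one factor $\Mb_{0,4}$ or $\Mb_{1,1}$, and all other factors $\Mb_{0,3}$. We say that it has type $(0,4)$ or $(1,1)$, respectively.

In genus zero, the class $\kappa_1$ on $\Mb_{0,k}$ is ample and has degree one on every one-dimensional stratum \cite{ACG}. These strata span $H_2(\Mb_{0,k},\Q)$ \cite{Keel}.

In positive genus, let $E\subseteq\Mb_{g,n}$ be obtained by attaching a varying curve of $\Mb_{1,1}$ to a fixed curve of $\Mb_{g-1,n+1}$. For $(g,n)=(1,1)$, put $E=\Mb_{1,1}$. Every stratum of type $(1,1)$ is numerically a positive multiple of $E$. If $(g,n)\neq(1,1)$, then the boundary divisor $\Delta_{1,\emptyset}$ satisfies $\Delta_{1,\emptyset}\cdot E<0$.

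Let $f:\Mb_{0,g+n}\to\Mb_{g,n}$ attach a fixed one-pointed nodal rational curve at each of the first $g$ points.

\begin{thm}[{\cite[Theorem~0.3]{GKM}}]\label{thm:GKM}
A divisor $D$ on $\Mb_{g,n}$ is nef if and only if it has nonnegative degree on every one-dimensional stratum and $f^*D$ is nef. The second condition is omitted when $g+n\leq3$.
\end{thm}

\subsection{Orbifold structures and elliptic tails}

The stack $\Ms_{g,n}[r]$ is obtained from $\Ms_{g,n}$ by extracting an $r$-th root of each local branch of the boundary, see \cite[Section~2]{EF1}. The space $\Mt_{g,n}[r]$ is simply connected and has quotient singularities. The group $\Gamma_{g,n}[r]$ acts properly on it, with quotient $\Mb_{g,n}$.

An \emph{elliptic tail} of a stable curve is an unmarked irreducible component of arithmetic genus one that meets the rest of the curve in one point. Varying all $k$ elliptic tails of a given curve defines a map $(\Mb_{1,1})^k\to\Mb_{g,n}$. We call its image a \emph{tail class}. The tail classes partition $\Mb_{g,n}$. By convention, $\Mb_{1,1}$ is a single tail class, with $k=1$.

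\begin{prop}\label{prop:tails}
If $r\leq6$, then there is a nonconstant holomorphic map $\C\to\Mt_{g,n}[r]$. If $r=5$, then the preimage in $\Mt_{g,n}[r]$ of any tail class has compact connected components.
\end{prop}

\begin{proof}
Fix a tail class with $k$ tails. Let $\mathcal E$ be the reduced fibre product of $(\Ms_{1,1})^k$ and $\Ms_{g,n}[r]$ over $\Ms_{g,n}$. The stack $\Ms_{1,1}[r]$ is a $\mu_2$-gerbe over the triangle orbifold $\mathbb P^1(2,3,r)$, and each node that persists throughout the family contributes a $\mu_r$-gerbe. Thus $\mathcal E$ is an iterated finite gerbe over $\mathbb P^1(2,3,r)^k$.

If $r\leq6$, the triangle orbifold is spherical or Euclidean, so it receives a nonconstant map from $\C$. Finite gerbes over $\C$ are trivial. Taking $k\geq1$, we obtain a nonconstant map $\C\to\Ms_{g,n}[r]$, which lifts to the universal cover.

If $r=5$, then $\pi_1(\mathcal E)$ is finite. In the deformation space of any curve in the tail class, that class is the smooth locus where only the tails deform. Hence the map from $\mathcal E$ to the reduced preimage of the class in $\Ms_{g,n}[5]$ is a local isomorphism in charts. Any lift of the compact universal cover of $\mathcal E$ therefore has open and compact image in the preimage of the class in $\Mt_{g,n}[5]$. These images cover that preimage, which proves the second assertion.
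\end{proof}

\section{Quantum representations}\label{sec:quantum}

Throughout Sections~\ref{sec:quantum} and~\ref{sec:main}, we fix a level $r\geq5$ with $r\neq6$.

\subsection{Skein theory}

Let $A$ be a primitive $4r$-th root of unity. Write $A^2=e^{i\alpha}$ and $[k]=\sin k\alpha/\sin\alpha$. Note that $r\alpha$ is an odd multiple of $\pi$.

We use the $SU(2)$ modular functor defined by the Kauffman bracket at $A$, which is the theory with $p=2r$ in \cite{BHMV}. Its colours are $0,\ldots,r-2$. A triple of colours is admissible if it satisfies the triangle inequalities and its sum is even and at most $2r-4$.

For an $n$-tuple $\lambda$ of colours, the block $V^A_{g,n}(\lambda)$ is a projective representation of $\PMod_{g,n}$. It has a basis indexed by the admissible colourings of the graph dual to any pants decomposition. Its dimension $N_{g,n}(\lambda)$ is independent of $A$. Let $I$ be the set of even colours. Then
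\begin{equation}\label{eq:handle}
N_{1,1}(\mu)=r-1-\mu\geq1\quad(\mu\in I),\qquad N_{1,1}(\mu)=0\quad(\mu\notin I).
\end{equation}

For a simple closed curve $c$, let $\Pi^c_a$ be the projection onto the summand in which $c$ has colour $a$. Conjugation by a mapping class $\varphi$ takes $\Pi_a^c$ to $\Pi_a^{\varphi(c)}$. We need the following standard formulas \cite{BHMV,KL}.
\begin{enumerate}[label=Q\arabic*.]
\item Up to a scalar, the Dehn twist about $c$ acts by
\[
T_c=\sum_a(-A)^{a(a+2)}\Pi_a^c .
\]
The curve $c$ coloured by $1$ acts by $Z_c=-2\sum_a\cos((a+1)\alpha)\,\Pi^c_a$.

\item The involutions $\varepsilon_c=\sum_a(-1)^a\Pi_a^c$ commute with one another up to sign. Indeed, $(-1)^r\varepsilon_c$ is the curve $c$ coloured by $r-2$, and changing a crossing between two strands of this colour multiplies a skein by $(-1)^r$. See \cite[Section~7]{BHMV}.

\item On $V^A_{0,4}(2,2,2,2)$, if $c$ and $c'$ meet twice, then $\Pi_0^c$ and $\Pi_0^{c'}$ have rank one and $\Tr(\Pi_0^c\Pi_0^{c'})=[3]^{-2}$.

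\item On $V^A_{1,1}(2m)$, let $e_a$, for $m\leq a\leq r-2-m$, be the basis adapted to $c$. If $c'$ meets $c$ once, then
\[
Z_{c'}e_a=e_{a+1}+u_{a-1}e_{a-1},\qquad
u_a=\frac{[a+m+2][a-m+1]}{[a+1][a+2]},
\]
where basis vectors outside the stated range are zero.
\end{enumerate}

\subsection{Two non-unitary blocks}

Call a block \emph{unitary} if some positive definite Hermitian form is preserved up to scalars. The next two lemmas are close to known results on infinite quantum images, see \cite{Fun,Mas,Kor}. We prove the exact statements needed here.

Every primitive $r$-th root of unity is of the form $A^4$. We may therefore choose $A$ so that $A^4=e^{2\pi ik/r}$, where $k$ is $(r-1)/2$, $r/2-1$ or $r/2-2$ in the three respective cases below. For this choice,
\begin{equation}\label{eq:choice}
\cos2\alpha=
\begin{cases}
-\cos(\pi/r),&r\text{ odd},\\
-\cos(2\pi/r),&r\equiv0\pmod4,\\
-\cos(4\pi/r),&r\equiv2\pmod4.
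\end{cases}
\end{equation}

\begin{lem}\label{lem:sphere}
For some $A$, the block $V^A_{0,4}(2,2,2,2)$ is not unitary.
\end{lem}

\begin{proof}
The eigenvalues of $T_c$ on the colours $0,2,4$ are $1,A^8,A^{24}$, the last being absent when $r=5$. Since $r\nmid6$, the projection $\Pi_0^c$ is a spectral projection of $T_c$. If the block were unitary, both projections in Q3 would be orthogonal, so $[3]^{-2}\leq1$. But \eqref{eq:choice} gives $-1<\cos2\alpha<0$, and hence $|[3]|=|1+2\cos2\alpha|<1$.
\end{proof}

\begin{lem}\label{lem:torus}
If $r\geq7$, then $V^A_{1,1}(\mu)$ is not unitary for some $A$ and some $\mu\in I$.
\end{lem}

\begin{proof}
Put $J=3/2$ for odd $r$, $J=3$ for $r=10$, and $J=2$ for all other even $r$. Let $\mu=2m$, where $m=r/2-1-J$. Index the basis in Q4 by $j=a+1-r/2$, so that $|j|\leq J$.

As $-A$ has order $4r$, the eigenvalues of $T_c$ at $j$ and $j'$ agree precisely when
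\[
(j-j')(j+j'+r)\equiv0\pmod{4r}.
\]
This forces $r$ to divide the integer $j^2-j'^2$. Since $J^2<r$, we get $j'=\pm j$. The eigenvalues at $j$ and $-j$ agree only if $j\in2\Z$. In particular, the eigenvalue at $j=-3/2$ is simple for odd $r$, and the eigenvalue at $j=0$ is simple for even $r$.

The eigenvalues of $Z_c$ at $j$ and $-j$ are real and opposite. Thus $Z_c^2$ is a nonnegative function of $T_c$, and likewise $Z_{c'}^2$ is a nonnegative function of $T_{c'}$.

Suppose that the block is unitary. Then $Z_{c'}^2$ is positive semidefinite. Whenever $a$ corresponds to a simple eigenvalue of $T_c$, the projection $\Pi_a^c$ is orthogonal, so
\begin{equation}\label{eq:positive}
\Tr(\Pi_a^cZ_{c'}^2)\geq0 .
\end{equation}

For odd $r$, take $j=-3/2$, that is, $a=m$. The trace in \eqref{eq:positive} is
\[
u_m=\frac{2\sin(3\alpha/2)\sin\alpha}{\cos(\alpha/2)}
=4\sin^2(\alpha/2)\,(1+2\cos\alpha).
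\]
The root $A=e^{\pi i(r-2)/(2r)}$ is primitive of order $4r$, and it gives
\[
1+2\cos\alpha=1-2\cos(2\pi/r)<0.
\]

For even $r$, take $j=0$. The trace is now
\[
u_{a-1}+u_a=\frac{2\sin(J\alpha)\sin((J+1)\alpha)}{\cos\alpha}
=\begin{cases}
4\sin^2\alpha\,(1+2\cos2\alpha),&J=2,\\
8\sin^2\alpha\,\cos2\alpha\,(1+2\cos2\alpha),&J=3.
\end{cases}
\]
The choice \eqref{eq:choice} gives $\cos2\alpha<-1/2$ when $r\neq10$, and $-1/2<\cos2\alpha<0$ when $r=10$. In every case, \eqref{eq:positive} fails.
\end{proof}

\subsection{Hodge structures on conformal blocks}

The blocks define flat bundles on a smooth proper stack $\mathcal X_{g,n}$, which is a finite gerbe over $\Ms_{g,n}[4r]$. We take the same gerbe for all $A$ and $\lambda$. Its band acts by scalars, so the endomorphism bundles descend to $\Ms_{g,n}[4r]$.

The following is the existence theorem of the preprint \cite{God1}, applied to our modular functor. Its proof uses the companion preprint \cite{God2}.

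\begin{thm}[Godfard]\label{thm:Godfard}
For each $A$, the bundles $V^A_{g,n}(\lambda)$ carry VHS for which the separating and nonseparating gluing isomorphisms are isomorphisms of VHS, up to a shift of the Hodge indices on each summand indexed by the colour of the node.
\end{thm}

Define nef classes on $\Mb_{g,n}$ by
\[
\tau_{g,n}(\lambda)=\sum_A\tau\big(V^A_{g,n}(\lambda)\big),\qquad
L_{g,n}=\sum_{\lambda\in I^n}\tau_{g,n}(\lambda),
\]
where $A$ runs over all primitive $4r$-th roots of unity.

Let $\xi:\prod_v\Mb_{g_v,n_v}\to\Mb_{g,n}$ be the gluing map of a stable graph. Theorem~\ref{thm:Godfard} and \eqref{eq:tensor} give
\begin{equation}\label{eq:gluing}
\xi^*\tau_{g,n}(\lambda)
=\sum_{\nu}\sum_v\Big(\prod_{w\neq v}N_{g_w,n_w}(\nu_w)\Big)\,
\operatorname{pr}_v^*\tau_{g_v,n_v}(\nu_v).
\end{equation}
Here $\nu$ runs over the colourings of the graph that equal $\lambda$ on the legs, and $\nu_v$ lists the colours at $v$. Every term is nef. Formulas of this kind underlie the cohomological field theories of \cite{DM,God1}.

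By Lemmas~\ref{lem:griffiths}(1), \ref{lem:sphere} and~\ref{lem:torus}, we have
\begin{align}
\deg\tau_{0,4}(2,2,2,2)&>0,\label{eq:pos04}\\
\deg\tau_{1,1}(\mu)&>0\quad\text{for some }\mu\in I,\text{ if }r\geq7.\label{eq:pos11}
\end{align}

\section{Main construction}\label{sec:main}

We first deduce ampleness from the two inequalities above, and then pass from order $4r$ to order $r$.

\subsection{The Frobenius--Perron average}

The Frobenius--Perron dimensions
\[
d_a=\frac{\sin((a+1)\pi/r)}{\sin(\pi/r)}
\]
are positive and satisfy $d_ad_c=\sum_bN_{0,3}(a,b,c)\,d_b$. Put $R=\sum_{a\in I}d_a^2$ and
\[
\Theta_k=\sum_{\lambda\in I^k}d_{\lambda_1}\cdots d_{\lambda_k}\,\tau_{0,k}(\lambda),\qquad k\geq4.
\]

\begin{prop}\label{prop:average}
We have
\[
\Theta_k=R^{k-4}(\deg\Theta_4)\,\kappa_1,\qquad \deg\Theta_4>0.
\]
Consequently, $\sum_{\lambda\in I^k}c_\lambda\tau_{0,k}(\lambda)$ is ample whenever all $c_\lambda$ are positive.
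\end{prop}

\begin{proof}
The multiplication rule for the $d_a$ gives
\begin{equation}\label{eq:prune}
\sum_{a,b\in I}d_ad_b\,N_{0,3}(a,b,c)=
\begin{cases}R\,d_c,&c\in I,\\0,&c\notin I.\end{cases}
\end{equation}
The dual tree of a one-dimensional stratum $F\subseteq\Mb_{0,k}$ has one vertex of valence four and $k-4$ vertices of valence three. Compute $\Theta_k\cdot F$ by \eqref{eq:gluing}.

If $k>4$, some trivalent vertex carries two legs. By \eqref{eq:prune}, summing over their colours removes this vertex, turns its third edge into a leg of colour $c\in I$ and weight $d_c$, and contributes a factor $R$. Induction gives $\Theta_k\cdot F=R^{k-4}\deg\Theta_4$. This is independent of $F$, which proves the formula in real cohomology. Positivity follows from \eqref{eq:pos04}.

Finally, a combination with positive coefficients is the sum of a small positive multiple of $\Theta_k$ and a nef class.
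\end{proof}

\subsection{Ampleness in positive genus}

\begin{thm}\label{thm:ample}
If $r\geq7$, then $L_{g,n}$ is ample. If $r=5$, then every irreducible curve $C\subseteq\Mb_{g,n}$ with $L_{g,n}\cdot C=0$ lies in a tail class.
\end{thm}

\begin{proof}
Write $L=L_{g,n}$. We begin with two observations valid in both cases.

First, $L$ has positive degree on every stratum of type $(0,4)$. Indeed, colour every edge and leg of its graph by $2$. The triple $(2,2,2)$ is admissible because $r\geq5$, so this colouring contributes positively to \eqref{eq:gluing} by \eqref{eq:pos04}.

Second, when $g+n\geq4$, we have
\[
f^*L=\sum_{\mu\in I^g,\ \lambda\in I^n}
N_{1,1}(\mu_1)\cdots N_{1,1}(\mu_g)\,\tau_{0,g+n}(\mu,\lambda).
\]
This class is ample by \eqref{eq:handle} and Proposition~\ref{prop:average}.

Suppose that $r\geq7$, and choose $\mu$ as in \eqref{eq:pos11}. If $(g,n)\neq(1,1)$, there is $\lambda\in I^n$ with $N_{g-1,n+1}(\lambda,\mu)>0$. For $n\geq1$, take $\lambda=(\mu,0,\ldots,0)$. For $n=0$, use $N_{g-1,1}(\mu)\geq N_{1,1}(\mu)$. Thus $L\cdot E>0$ by \eqref{eq:gluing}, and the same inequality is immediate for $(g,n)=(1,1)$.

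Let $H$ be ample. There are finitely many strata, so $L-\epsilon H$ satisfies the conditions of Theorem~\ref{thm:GKM} for small rational $\epsilon>0$. It is therefore nef, and $L$ is ample.

Now let $r=5$ and $L\cdot C=0$. We argue by induction on $g$, and may assume $(g,n)\neq(1,1)$. For every divisor $D$ with $D\cdot E=0$, the two observations and Theorem~\ref{thm:GKM} show that $L\pm\epsilon D$ are nef for small $\epsilon$. Hence $D\cdot C=0$. It follows that $C$ is numerically a positive multiple of $E$. In particular, $\Delta_{1,\emptyset}\cdot C<0$, so $C$ is the image of a curve
\[
C'\subseteq\Mb_{1,1}\times\Mb_{g-1,n+1}.
\]

On this product, $\xi^*L-\operatorname{pr}_2^*L_{g-1,n+1}$ is nef by \eqref{eq:handle} and \eqref{eq:gluing}. Thus $\operatorname{pr}_2(C')$ is a point or a curve of degree zero for $L_{g-1,n+1}$. If $g=1$, it is a point by Proposition~\ref{prop:average}. If $(g,n)=(2,0)$, the whole divisor $\Delta_{1,\emptyset}$ is a tail class. In the remaining cases, $\operatorname{pr}_2(C')$ lies in a tail class by induction, and its tails remain tails after gluing. In each case, $C$ lies in a tail class.
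\end{proof}

\subsection{Descent to order $r$}

\begin{thm}\label{thm:descent}
There is a VHS $\mathbb W$ on $\Ms_{g,n}[r]$ whose pullback to $\mathcal X_{g,n}$ has the same null discs as
\[
\mathbb V=\bigoplus_A\bigoplus_{\lambda\in I^n}V^A_{g,n}(\lambda).
\]
If $r\geq7$, then every null disc for $\mathbb W$ is constant.
\end{thm}

\begin{proof}
Let $V$ be one of the summands, and let $B$ and $W$ be as in Lemma~\ref{lem:commutant}. Then $W$ is a VHS on $\Ms_{g,n}[4r]$.

By Q2, the conjugations by the operators $\varepsilon_c$ are commuting involutions of the finite-dimensional space $\End V$. They generate a finite group. Hence there are finitely many $\varepsilon_c$ up to scalars, and therefore finitely many altogether, since $\varepsilon_c^2=1$. The mapping class group permutes them, so they belong to $B$.

The number $(-A)^r$ is a fourth root of unity, and $a(a+2)$ modulo $4$ depends only on the parity of $a$. By Q1,
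\[
T_c^r\in\C\,1+\C\,\varepsilon_c\subseteq B.
\]
Thus $T_c^r$ acts trivially on $W$, and the local system $W$ descends to $\Ms_{g,n}[r]$.

In charts, the map $\Ms_{g,n}[4r]\to\Ms_{g,n}[r]$ raises the boundary coordinates to the fourth power. Its local deck transformations act on $W$ through products of the $T_c^r$, so the local period maps are invariant under them. These maps therefore descend holomorphically. The descended maps are horizontal off the boundary, and hence everywhere. This shows that $W$ descends as a VHS.

Let $\mathbb W$ be the sum of these variations over $A$ and $\lambda$. The first assertion follows from Lemma~\ref{lem:commutant}. Any germ of a disc in a chart of $\Ms_{g,n}[r]$ lifts to a chart of $\mathcal X_{g,n}$ after the substitution $t\mapsto t^4$. Since $\tau(\mathbb V)=L_{g,n}$, the second assertion follows from Theorem~\ref{thm:ample} and Lemma~\ref{lem:griffiths}(2).
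\end{proof}

\section{Uniformization of $\Ms_{g,n}[r]$}\label{sec:unif}

We now apply $\mathbb W$ to the universal cover. The argument does not require its monodromy group to be discrete.

\subsection{Holomorphic convexity}

We use the following theorems.
\begin{enumerate}[label=U\arabic*.]
\item Let $Y$ be a connected projective manifold and let $d\geq1$. The covering of $Y$ corresponding to the intersection of the kernels of all semisimple representations $\pi_1(Y)\to GL_d(\C)$ is holomorphically convex \cite{Eys}.
\item A resolution of a normal variety with quotient singularities induces an isomorphism on fundamental groups \cite[Theorem~7.8]{Kol}.
\item Let $Q'\to Q$ be holomorphic. Suppose that each point of $Q$ has a neighbourhood whose preimage is a disjoint union of open sets, each finite over that neighbourhood. If $Q$ is Stein, then so is $Q'$ \cite{LB}.
\item If the fibres of a holomorphic map have compact connected components, then collapsing these components gives a proper holomorphic map onto a complex space, through which the original map factors \cite{Car}.
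\end{enumerate}

By U2, statement U1 also holds for normal projective varieties with quotient singularities. Indeed, one applies U1 to a resolution, and holomorphic convexity descends along a proper modification of a normal space.

\begin{lem}\label{lem:convex}
Let a countable discrete group $\Lambda$ act properly and holomorphically on a connected normal complex space $P$. Let $P/\Lambda\to Q$ be a proper holomorphic map to a Stein space. If the fibres of $P\to Q$ have compact connected components, then $P$ is holomorphically convex. If these components are points, then $P$ is Stein.
\end{lem}

\begin{proof}
Let $P\to Q'$ be the proper map given by U4. The group $\Lambda$ acts properly on $Q'$. The induced map $Q'/\Lambda\to Q$ is proper with countable fibres, so it is finite. Thus $Q'/\Lambda$ is Stein. The quotient map of a proper action satisfies the hypothesis of U3, so $Q'$ is Stein. Finally, $P$ is proper over $Q'$, and it is finite over $Q'$ in the second case.
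\end{proof}

\subsection{Orders at least seven}\label{subsec:seven}

\begin{thm}\label{thm:main}
Let $g\geq1$ and $r\geq2$. Then $\Mt_{g,n}[r]$ is Kobayashi hyperbolic if and only if $r\geq7$. For $r\geq7$, the following also hold.
\begin{enumerate}
\item The space $\Mt_{g,n}[r]$ is Stein.
\item For some normal subgroup $\Gamma'\subseteq\Gamma_{g,n}[r]$ of finite index, the projective variety $Y=\Mt_{g,n}[r]/\Gamma'$ is Kobayashi hyperbolic, and every positive-dimensional irreducible subvariety of $Y$ is of general type.
\end{enumerate}
\end{thm}

We prepare the proof with a construction that also applies to $r=5$. Write $\Mt=\Mt_{g,n}[r]$ and $\Gamma=\Gamma_{g,n}[r]$. Let $\rho:\Gamma\to GL_d(\C)$ be the monodromy of $\mathbb W$, and let $\Phi:\Mt\to\mathcal D$ be its equivariant period map. A germ of a holomorphic disc in $\Mt$ lifts to an orbifold chart after a finite ramified cover. Hence its composition with $\Phi$ is horizontal.

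By Selberg's lemma, choose a normal subgroup $\Gamma'\subseteq\Gamma$ of finite index with $\rho(\Gamma')$ torsion-free. The space $Y=\Mt/\Gamma'$ has quotient singularities and is finite over $\Mb_{g,n}$, so it is projective. Its fundamental group is the quotient of $\Gamma'$ by the subgroup generated by the point stabilizers \cite{Arm}. These stabilizers are finite, so $\rho$ kills them. By H2 and Clifford's theorem, $\rho$ therefore defines a semisimple representation of $\pi_1(Y)$.

Let $X\to Y$ be the covering given by U1 in rank $d$. Then $X$ is holomorphically convex, and
\[
X=\Mt/\Lambda\quad\text{for a subgroup }\Lambda\subseteq\Gamma'\cap\ker\rho.
\]
In particular, $\Phi$ descends to $X$. On the normalization of a compact curve in $X$, it defines a VHS with trivial monodromy. By H1,
\begin{equation}\label{eq:constant}
\Phi\text{ is constant on every irreducible compact curve in }X.
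\end{equation}
Note also that compact analytic subsets of $X$ are finite over $Y$, and hence projective.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $r\leq6$, Proposition~\ref{prop:tails} excludes hyperbolicity. Let $r\geq7$. By Theorem~\ref{thm:descent}, the fibres of $\Phi$ are discrete, both on $\Mt$ and on $X$.

By \eqref{eq:constant}, the space $X$ contains no compact curves, and hence no positive-dimensional compact analytic subsets. Being holomorphically convex, it is Stein. Lemma~\ref{lem:convex}, with $P=\Mt$ and $Q=X$, proves (1).

A holomorphic map $\C\to Y$ lifts to $X$. Its composition with $\Phi$ is constant by H3, so the map itself is constant. Brody's theorem for compact complex spaces \cite{Kob} shows that $Y$ is hyperbolic.

A resolution of any positive-dimensional irreducible subvariety of $Y$ inherits a VHS with generically immersive period map. A projective manifold carrying such a VHS is of general type \cite{BC}. This proves (2).

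It remains to show that distinct points $x,x'\in\Mt$ have positive Kobayashi distance. This is clear if their images in $Y$ differ. If they have the same image $y$, choose a neighbourhood $U$ of $y$ such that $x$ and $x'$ lie in different components of its preimage. The Kobayashi distance of $Y$ induces its topology \cite{Kob}, so $U$ contains a ball about $y$ of some radius $\epsilon>0$. Any chain of discs from $x$ to $x'$ traces a path that leaves the preimage of $U$. Its length is therefore at least $\epsilon$.
\end{proof}

\begin{rmk}
If $r\geq7$ is odd and $(g,n)\neq(1,1),(2,0)$, then $\Ms_{g,n}[r]$ has a finite \'etale cover by a manifold \cite[Theorem~1.1]{EF1}. In this case, $\Mt$ is a Stein manifold, and $Y$ can be chosen smooth.
\end{rmk}

\subsection{Order five}

\begin{thm}\label{thm:five}
The space $\Mt_{g,n}[5]$ is holomorphically convex and is not Stein.
\end{thm}

\begin{proof}
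Keep the notation of Section~\ref{subsec:seven}, and let $X\to Q$ be the Remmert reduction. Its fibres are connected and projective, so any two points in a fibre are joined by a chain of compact curves in that fibre.

By \eqref{eq:constant} and Theorem~\ref{thm:descent}, the form $\omega_{\mathbb V}$ vanishes over the image in $\Mb_{g,n}$ of each such curve. That image has degree zero for $L_{g,n}$, so it lies in a tail class by Theorem~\ref{thm:ample}. Since tail classes are disjoint, each fibre of $X\to Q$ maps into a single class.

Proposition~\ref{prop:tails} now shows that the fibres of $\Mt\to Q$ have compact connected components. Lemma~\ref{lem:convex} gives holomorphic convexity. The same proposition gives positive-dimensional compact analytic subsets of $\Mt$, so $\Mt$ is not Stein.
\end{proof}

\section{The Bogomolov--Katzarkov surfaces}\label{sec:BK}

\subsection{Construction}

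Let $S\to C$ be a non-isotrivial fibration of a smooth projective surface over a curve. Assume that its general fibre has genus $g\geq2$, and that its singular fibres are reduced and nodal. Choose a connected finite cover $C'\to C$ with ramification index $r$ at every point above a critical value.

Over each node, $S\times_CC'$ has a singularity $xy=u^r$. Give it the orbifold chart
\[
(z,w)\longmapsto(x,y,u)=(z^r,w^r,zw),
\]
and call the resulting orbifold $S(r)$. The surfaces of \cite{BK,EF1} are these orbifolds and their finite \'etale covers, which have the same universal cover.

\subsection{The remaining exponents}

\begin{thm}\label{thm:BK}
For every $r\geq7$, the complex space underlying the universal cover of $S(r)$ is holomorphically convex. If $S\to C$ is stable, it is Stein.
\end{thm}

\begin{proof}
Let $S^{\mathrm{st}}\to C$ be the stable model. Since the fibration is not isotrivial, the classifying map $S^{\mathrm{st}}\to\Mb_{g,1}$ is finite. Each local branch of the boundary of $\Ms_{g,1}$ pulls back to a divisor on $S$ supported on singular fibres. Every branch of such a fibre pulls back with multiplicity $r$ to the charts of $S(r)$. We therefore obtain a morphism
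\[
S(r)\longrightarrow\Ms_{g,1}[r].
\]

Let $P$ be the space underlying the universal cover of $S(r)$, and let $\Lambda$ be the kernel of $\pi_1(S(r))\to\Gamma_{g,1}[r]$. The induced map $P/\Lambda\to\Mt_{g,1}[r]$ is proper, because $\pi_1(S(r))/\Lambda$ acts cocompactly on its source and properly on its target. The target is Stein by Theorem~\ref{thm:main}. If $S=S^{\mathrm{st}}$, the fibres of $P\to\Mt_{g,1}[r]$ are discrete, and Lemma~\ref{lem:convex} shows that $P$ is Stein.

In general, a positive-dimensional connected component of a fibre lies over a tree of rational curves contracted by $S\to S^{\mathrm{st}}$. Near the image of this tree, the stable model is either smooth over $C$ or has equation $xy=t^k$, where $t$ is a coordinate on $C$. Let $U\subseteq S$ be the preimage of a small standard neighbourhood of that point.

The set $U$ is simply connected, and $U\setminus\{t=0\}$ has fundamental group $\Z$ or $\Z^2$. This abelian group is consequently generated by meridians of the components of $\{t=0\}$. Extracting $r$-th roots along these components thus gives an orbifold with finite fundamental group. The part of $S(r)$ over $U$ is a finite \'etale cover of that orbifold. Hence the preimage of the tree in $P$ has compact connected components, and Lemma~\ref{lem:convex} applies.
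\end{proof}

Theorem~\ref{thm:BK} settles the exponents $8,12,16,20,24$ excluded in \cite[Theorem~1.2]{EF1}. Our method stops at order six, where $[3]=2$ for every $A$ and the proof of Lemma~\ref{lem:sphere} fails. The entire curves of Proposition~\ref{prop:tails} exclude hyperbolicity at this order, but they do not exclude the Stein property.

\begin{ques}
Is $\Mt_{g,n}[6]$ Stein for every $g\geq1$?
\end{ques}

\end{document}
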